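\documentclass[10pt]{amsart}

\usepackage{amsfonts,amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\def\qq{\mathbb{Q}}
\def\zz{\mathbb{Z}}
\def\cc{\mathbb{C}}
\def\ff{\mathbb{F}}
\def\CC{\mathcal{C}}
\def\VV{\mathcal{V}}
\def\XX{\mathcal{X}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Frac}{\operatorname{Frac}}

\numberwithin{equation}{section}

\begin{document}

\title{Specialization and relative Mordell--Lang over curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 11G10, secondary 11G50, 14G20, 14K15.}

\keywords{Abelian scheme, Chabauty's method, continued fraction, Mordell--Lang conjecture, Serre--Tate coordinates, specialization, unlikely intersection.}

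\begin{abstract}
Let $A$ be an abelian scheme with big monodromy over a curve defined over a number field, let $\Gamma$ be a group of sections, and let $X\subset A$ have codimension $c\geq2$. We show that the parameters at which $X$ is met by a section in $\Gamma$ not contained in $X$ have bounded degree, and that they are finite in number if the rank of $\Gamma$ is less than $c$. These are cases of the relative Mordell--Lang problem in which no bound for the height is available. The proof is $p$-adic. As an application we bound the degrees of partial quotients in pencils of hyperelliptic continued fractions.
\end{abstract}

\maketitle
\thispagestyle{empty}

\tableofcontents

\section{Introduction}

Let $S$ be a curve over a number field $K$, let $A\to S$ be an abelian scheme without constant part, and let $\Gamma\subset A(S)$ be a group of sections. By a theorem of J.~Silverman \cite{silv}, the points $t\in S(\bar K)$ at which a non-zero element of $\Gamma$ vanishes have bounded height. This comes from the variation of the canonical height along a section, which was determined by J.~Tate \cite{tate} and W.~Green \cite{green} and explained in terms of height jumps by O.~Biesel, D.~Holmes and R.~de Jong \cite{bhdj}. If the generic fiber is geometrically simple of dimension at least two, these points are even finite in number. This was shown by D.~Masser and U.~Zannier \cite{mz1} \cite{mz2} and by F.~Barroero and L.~Capuano \cite{bc}, who combine the height bound with point counting.

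Now replace the zero section by an arbitrary closed subset $X\subset A$, and put
\[ E(X,\Gamma)=\{t\in S(\bar K) : \gamma(t)\in X \text{ for some } \gamma\in\Gamma \text{ with } \gamma(S)\not\subset X\}. \]
Outside this set, every solution of the Mordell--Lang problem in the fiber at $t$ comes from the generic fiber. If that fiber is geometrically simple and $X$ has codimension at least two, the Zilber--Pink conjecture predicts that $E(X,\Gamma)$ is finite. As soon as $X$ has fibers of positive dimension, however, the height bound is lost. F.~Amoroso, Masser and Zannier \cite{amz} proved a substitute for tori, and asked whether $E(X,\Gamma)$ has bounded height for abelian schemes too. They raised the question already for cyclic $\Gamma$ and a family of curves $X$.

We study $E(X,\Gamma)$ for families with big monodromy, by bounding degrees instead of heights. We prove that if $X$ has codimension $c\geq 2$, then the points of $E(X,\Gamma)$ have bounded degree over $K$, whatever the rank of $\Gamma$ (Theorem~\ref{degree}). If the rank is less than $c$, then $E(X,\Gamma)$ is finite (Theorem~\ref{finite}). In particular, the predicted finiteness holds for the multiples of one section and every $X$ of codimension at least two. In rank at least $c$ we obtain a further restriction (Theorem~\ref{tuples}), but we do not prove finiteness.

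The proof uses a single large prime $p$. We first show that, uniformly in $\gamma$, each residue disc of $S$ contains a bounded number of solutions of $\gamma(t)\in X$. Here $t$ may be arbitrarily ramified, and the difficulty lies with those $\gamma$ that are $p$-adically close to a section contained in $X$. We then show that only finitely many residue discs contain a solution at all. Otherwise the solutions have a limit with generic, hence ordinary, reduction. At such a point Frobenius forces linear relations between the differentials of the Serre--Tate coordinates, and these contradict the Ax--Schanuel theorem. The conjugates of a solution are solutions for the same $\gamma$, so the two statements together bound the degree.

\subsection{Outline of the paper}
Section~\ref{prelims} recalls the results that we use. Our theorems are stated in Section~\ref{main} and compared with earlier work in Section~\ref{connection}. Section~\ref{diffeq} contains the input from characteristic zero, which Section~\ref{contact} transfers to large characteristic. The two $p$-adic statements are proven in Sections~\ref{onedisc} and~\ref{manydiscs}, and the theorems are deduced in Sections~\ref{proofs} and~\ref{cf}. The appendix contains the rigidity result for Frobenius used in Section~\ref{manydiscs}.

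\section{Preliminaries}\label{prelims}

Throughout, $K$ is a number field, $S$ is a smooth geometrically connected curve over $K$ with smooth completion $\bar S$, and $A\to S$ is an abelian scheme of relative dimension $g$. The group $A(S)$ is finitely generated.

\begin{definition}[Big monodromy]
We say that $A$ has \emph{big monodromy} if the image of $\pi_1(S(\cc))$ acting on the first homology of a fiber is Zariski dense in $\Sp_{2g}$. This does not depend on the embedding of $K$ in $\cc$, and is preserved under finite base change. It implies that the geometric generic fiber is simple and non-constant, with endomorphism ring $\zz$.
\end{definition}

\begin{definition}[The universal vector extension]
Let $0\to\omega\to A^\natural\to A\to0$ be the universal vector extension \cite{mm}. Its Lie algebra $H$ is the relative de Rham homology, with Gauss--Manin connection $\nabla$. We write $h\mapsto\bar h$ for the projection $H\to\Lie A$, and $x^\natural$ for a lift to $A^\natural$ of a point $x$ of $A$. The \emph{logarithmic derivative} is an algebraic $H$-valued $1$-form $\vartheta$ on the total space of $A^\natural$, characterized by
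\[ \vartheta(\exp\tilde z)=\nabla\tilde z \]
for formal or analytic sections $\tilde z$ of $H$; see \cite{bp}. It is additive and closed, and it restricts to the Maurer--Cartan form on each fiber. For a section $f$ of $\omega$ we have $\vartheta(f)=\nabla f$.
\end{definition}

\begin{definition}[Prolongation over the boundary]\label{prolong}
Suppose that $A$ has semistable reduction. Let $G$ and $G'$ be the identity components of the N\'eron models of $A$ and $A^\vee$ over $\bar S$. The Poincar\'e biextension extends to $G\times G'$ (cf.\ \cite[Section 2]{bhdj}), so each point of $G$ determines an extension of $G'$ by $\mathbb{G}_m$. The splittings of its Lie algebra sequence form an extension $G^\natural$ of $G$ by a vector bundle, prolonging $A^\natural$; see \cite[I.5]{mm}. We keep the notation $\omega$ and $H$.

Let $\xi$ be a boundary point and $B$ the abelian quotient of $G_\xi$. On the fiber at $\xi$ the biextension is pulled back from $B\times B^\vee$ \cite[IX.5]{sga7}. Hence $G^\natural_\xi$ arises from $B^\natural$ by pullback to $G_\xi$ and pushout along an inclusion of vector spaces. A linear retraction gives a homomorphism $G^\natural_\xi\to B^\natural$ above $G_\xi\to B$.
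\end{definition}

These objects can be reduced modulo almost all primes of $K$. In characteristic $p$ the Verschiebung of $G^\natural$ kills $\omega^{(p)}$, and so induces a homomorphism $s\colon G^{(p)}\to G^\natural$ with $s(\mathrm{Frob}\,y)=py^\natural$. For $a\in\Lie G$ put
\[ \Psi(a)=ds(a^{(p)})\in H,\qquad \psi(a)=\overline{\Psi(a)}\in\Lie G. \]
For an abelian variety $ds$ is injective, its image is the conjugate filtration, and $\psi$ is the Hasse--Witt operator, whose determinant is non-zero exactly in the ordinary case. In a family, $\Psi(a)$ is horizontal for every $a$. See \cite{oda} and \cite{katz1}.

\begin{prop}\label{cartier}
Let $\xi$ be a point of $\bar S$ over an algebraically closed field of large characteristic $p$. Then $ds$ is injective at $\xi$. If $y\in G_\xi$ has order $p$, then $py^\natural\in\omega_\xi\subset H_\xi$ is not in the image of $ds$.
\end{prop}
\begin{proof}
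For an abelian variety, $py^\natural$ is up to sign the logarithmic differential on the dual variety attached to $y$. It is non-zero and fixed by the Cartier operator, whereas that operator kills the differentials lying in the conjugate filtration. At a boundary point apply this to $B$, using $G^\natural_\xi\to B^\natural$. A torus has no points of order $p$ and its Verschiebung is an isomorphism, so both statements follow.
\end{proof}

We need two results on functional transcendence. In both, $A$ has big monodromy.

\begin{thm}[Andr\'e \cite{andre}]\label{andre}
Let $P_1,\dots,P_r\in A(S)$ be linearly independent. On a disc in $S(\cc)$ choose a horizontal symplectic basis $\mathbf h$ of $H$ and logarithms $z_i\in\Lie A$ of the $P_i$. The monodromy group of these data is Zariski dense in $\Sp_{2g}\ltimes(\mathbb{G}_a^{2g})^r$. Hence $(\mathbf h,z_1,\dots,z_r)$ is a generic point, over $\cc(S)$, of the product of $(\Lie A)^r$ with the variety of symplectic bases of $H$.
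\end{thm}

We write $\tau$ for the normalized period matrix, and $\zeta(y)\in\cc^g$ for a logarithm of $y$ in the corresponding coordinates. In these coordinates the image $\bar h$ of a horizontal section is affine-linear in $\tau$. We write $\rk$ for the generic rank of a Jacobian matrix.

\begin{thm}[Gao \cite{gao}]\label{gao}
Let $U$ be a polydisc and let $t_1,\dots,t_d\colon U\to S(\cc)$ be non-constant holomorphic maps. Assume that the $A_{t_l}$ are pairwise non-isogenous over an algebraic closure of the field of meromorphic functions on $U$. For each $l$ let $y_{l,1},\dots,y_{l,k}\colon U\to A(\cc)$ be $\zz$-linearly independent holomorphic lifts of $t_l$. Then
\[ \operatorname{trdeg}_\cc \cc\bigl(t_l,y_{l,i},\tau(t_l),\zeta(y_{l,i})\bigr)_{l,i}\ \geq\ d\bigl(\tfrac12g(g+1)+kg\bigr)+\rk(t_l,y_{l,i})_{l,i}. \]
\end{thm}
\begin{proof}
This is \cite[Theorem 1.1]{gao}, once we know that the first term on the right is the dimension of the weakly special closure of the image of $U$. That closure is an orbit of the connected monodromy group of the Zariski closure of the image. The reductive quotient of this group surjects onto each factor of $\Sp_{2g}^d$. If it were a proper subgroup, two of the local systems would become isomorphic on a finite cover, by Goursat's lemma. The homomorphisms between them would form a Hodge structure of rank one and weight zero, giving an isogeny \cite[Section 4]{deligne}. So the reductive quotient is $\Sp_{2g}^d$, and by \cite{andre} the unipotent radical has the full dimension $2gdk$.
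\end{proof}

Finally, we use A.~Seidenberg's embedding theorem \cite{seid}. A field of characteristic zero with finitely many commuting derivations, finitely generated as a differential field, embeds in the differential field of meromorphic functions on a polydisc.

\section{Statement of the main results}\label{main}

From now on $A$ has big monodromy, $\Gamma\subset A(S)$ is a subgroup of rank $r$, and $X\subset A$ is a closed subset whose generic fiber has dimension at most $g-c$, where $2\leq c\leq g$.

\subsection{Bounded degree and finiteness}

\begin{thm}\label{degree}
The degrees $[K(t):K]$ of the points $t\in E(X,\Gamma)$ are bounded.
\end{thm}

By the Northcott property, $E(X,\Gamma)$ has only finitely many points below any given height. A positive answer to the question of \cite{amz} would therefore give finiteness in every rank. In small rank no such input is needed.

\begin{thm}\label{finite}
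If $r<c$, then $E(X,\Gamma)$ is finite.
\end{thm}

This is the case $d=1$ of the next result, which also applies in large rank.

\begin{thm}\label{tuples}
Let $d\geq1$ satisfy $d(c-1)\geq r$. There is no sequence $(\gamma_n,t_{n,1},\dots,t_{n,d})$ in $\Gamma\times S(\bar K)^d$ such that
\begin{enumerate}[label=(\alph*)]
\item $\gamma_n(S)\not\subset X$ and $\gamma_n(t_{n,l})\in X$ for all $n$ and $l$;
\item for each $n$ the fibers of $A$ at $t_{n,1},\dots,t_{n,d}$ are pairwise non-isogenous;
\item for each $l$ the points $t_{n,l}$ are pairwise distinct.
\end{enumerate}
In particular, for all but finitely many $t\in E(X,\Gamma)$ the $K$-conjugates of $A_t$ lie in at most $(r-1)/(c-1)$ isogeny classes.
\end{thm}

The three theorems are proven in Section~\ref{proofs}.

\subsection{Curves in their jacobians}

For a family of curves we have $c=g-1$, and Theorem~\ref{finite} reads as follows.

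\begin{cor}
Let $C\to S$ be a smooth proper curve of genus $g\geq3$, embedded in its jacobian $J$. Assume that $J$ has big monodromy, and let $\Gamma\subset J(S)$ have rank at most $g-2$. Then for all but finitely many $t\in S(\bar K)$, the only $\gamma\in\Gamma$ with $\gamma(t)\in C_t$ are the finitely many elements of $\Gamma\cap C(S)$.
\end{cor}

\subsection{Hyperelliptic continued fractions}

For a non-square polynomial $D(x)$ of even degree, $\sqrt{D(x)}$ has a continued fraction $[a_0,a_1,\dots]$ with polynomial partial quotients. Zannier \cite{zannier} showed that their degrees are eventually periodic for each fixed $D$. We obtain a bound that is uniform in a pencil.

\begin{cor}\label{fractions}
Let $f\in\bar\qq[x]$ be monic of degree $2g+2\geq6$, with $2g+1$ distinct critical values. There is an integer $n_0$ such that, for all but finitely many $t\in\cc$, the partial quotients of $\sqrt{f(x)-t}$ satisfy $\deg a_n\leq2$ for all $n\geq n_0$.
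\end{cor}

This applies for example to $f=x^{2g+2}+x$. For $g=2$ it amounts to the finiteness theorem of \cite{mz1} for Pell's equation. The proof is given in Section~\ref{cf}.

\section{Connection with earlier work}\label{connection}

Barroero, Capuano, T.~Ge and F.~Tropeano \cite{bcgt} formulate a relative Mordell--Lang conjecture, over bases of any dimension and for the division hull of $\Gamma$. They prove it for images of sections in certain abelian schemes. We treat only curves as bases, and only $\Gamma$ itself, but we allow $X$ to have fibers of positive dimension.

To see the difference, let $P_1,\dots,P_r$ be a basis of $\Gamma$, with $r\geq1$, and consider $X\times\{(P_1,\dots,P_r)\}$ in the fiber power $A^{r+1}$. The points of $E(X,\Gamma)$ come from its intersections with flat subgroup schemes of codimension $g$. The main theorem of \cite{bcgt} gives finiteness of these intersections outside a degeneracy locus, and this locus contains every positive-dimensional component of every fiber over $S$. For a constant abelian variety, Barroero, G.~Dill and L.~K\"uhne \cite{bdk} treat a degenerate problem of the same kind, on multiples of one curve meeting another, using a height inequality and the product theorem.

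Our method draws on the following sources. The last step, and the condition $r<c$, come from the method of T.~Skolem and C.~Chabauty. Congruence conditions on the parameters for a particular pencil were found by E.~V.~Flynn in the appendix to \cite{mz1}. The parallel between Manin's differential equations and divisibility by $p$ underlies work of A.~Buium \cite{buium1}, D.~Abramovich and J.~F.~Voloch \cite{av}, and E.~Hrushovski \cite{hrush}. The use of Frobenius to show that $p$-divisible points on a subvariety lie in few residue classes goes back to M.~Raynaud \cite{raynaud} and Buium \cite{buium2}. Proposition~\ref{serretate} is a version of formulas of N.~Katz \cite{katz2} and of Buium and Voloch \cite{bv}. The appendix is an infinitesimal variant of the rigidity of formal subtori, for which see C.-L.~Chai \cite{chai} and V.~Serban \cite{serban}.

\section{Differential equations}\label{diffeq}

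\subsection{Reductions}\label{reductions}
In proving Theorem~\ref{degree} and the first assertion of Theorem~\ref{tuples} we may enlarge $K$, shrink $S$, pass to a finite cover, and enlarge $\Gamma$ without changing its rank. So we assume that $A$ has semistable reduction, that the boundary points are rational, and that $X$ is the closure of its generic fiber. Thus $\dim X\leq g+1-c$.

The geometric generic fiber of $A$ is simple. By the Mordell--Lang theorem \cite{faltings} \cite{hindry}, the division hull of $\Gamma$ therefore meets the geometric generic fiber of $X$ in a finite set $\{x_1,\dots,x_m\}$. We may assume that the $x_j$ belong to $\Gamma$.

We may also replace $(X,\Gamma)$ by $([N]X,N\Gamma)$. Indeed, only finitely many $\gamma\in\Gamma$ have $N\gamma(S)\subset[N]X$, and each of them accounts for finitely many points of $E(X,\Gamma)$. So we assume that $\Gamma$ is free with basis $P_1,\dots,P_r$, and that $\Gamma\subset G(\bar S)$. Let $\CC_j\subset\Lie A$ be the tangent cone at $x_j$ of the generic fiber of $X$. It has dimension at most $g-2$.

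\subsection{Consequences of big monodromy}
Let $F\supset K$ be a field with $k$ commuting derivations. We view differentials as elements of $\Omega=F^k$. Let $t\in S(F)$ be non-constant, in the sense that some derivation does not kill it. A subspace $\VV\subset H_t$ is \emph{stable} if $\nabla\VV\subset\VV\otimes\Omega$.

\begin{prop}\label{diff}
Let $\VV\subset H_t$ be stable of dimension $n$, and let $\CC\subset\Lie A$ be a closed cone over $K(S)$ of dimension at most $g-2$. Choose lifts $P_i^\natural\in A_t^\natural(F)$ and constants $b_1,\dots,b_r\in F$, and put $\kappa=\sum b_i\vartheta(P_i^\natural)$.
\begin{enumerate}[label=(\alph*)]
\item If $n\leq g$, then $\VV$ maps injectively to $\Lie A_t$.
\item If $n=2$, the plane $\bar\VV$ meets $\CC$ only in $0$, also over $\bar F$. If $n=1$, $b\neq0$ and $\nabla\tilde z=\kappa$, then $\bar\VV$ and the image $z$ of $\tilde z$ span a plane with the same property.
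\item Let $\tilde w\in H_t$ have image $w\in\CC$. If $\nabla\tilde w-\kappa\in\VV\otimes\Omega$ and $n\leq\rk(t,w)$, then $b=0$ and $\tilde w=0$.
\item Let $x\in X_t(F)$. If $\vartheta(x^\natural)-\kappa\in\VV\otimes\Omega$ for some lift $x^\natural$, and $n\leq\rk(t,x)$, then $x=x_j(t)$ for some $j$.
\end{enumerate}
\end{prop}
\begin{proof}
By Seidenberg's theorem we may assume that all data are holomorphic functions on a polydisc, and that $b\in\cc^r$. Then $\VV$ has a horizontal basis $v_1,\dots,v_n$. Let $\tilde z_i$ be a logarithm of $P_i^\natural$, with image $z_i\in\Lie A$.

We claim that for $e\leq g$ and independent horizontal vectors $h_1,\dots,h_e$, the point $(\bar h_1,\dots,\bar h_e)$ of $(\Lie A)^e$ is generic over $\cc(S)$. By Theorem~\ref{andre} its locus is the closure of the image of an $\Sp(H)$-orbit. This locus is stable under $\operatorname{GL}(\Lie A)$, which is a quotient of the stabilizer of $\omega$. It contains an independent tuple, because every subspace of dimension at most $g$ meets some Lagrangian trivially. This proves the claim, and hence (a). If $b\neq0$, then by the same theorem $\sum b_iz_i$ is generic over the field generated by $\cc(S)$ and all horizontal vectors. So both planes in (b) are generic over $\cc(S)$, and (b) follows.

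In (c) we have $n\leq\rk(t,w)\leq g-1$. Integration gives
\[ \tilde w=\sum b_i\tilde z_i+h+\sum_{\nu=1}^n f_\nu v_\nu \]
with $h$ horizontal and $f_\nu$ holomorphic. If $b\neq0$ or $h\notin\VV$, then $w$ lies in an affine $n$-plane that depends only on $t$ and is generic over $\cc(S)$. For general $t$ this plane meets $\CC_t$ in dimension at most $n-2$, and not at all if $n<2$. This contradicts $\rk(t,w)\geq n$. So $b=0$ and $\tilde w\in\VV$. The same count for the generic linear $n$-plane $\bar\VV$ and $\CC\setminus\{0\}$ shows that $w=0$, and then $\tilde w=0$ by (a).

In (d), integration shows that $\zeta(x)$ lies in the field generated over $\cc$ by $\tau$, the $\zeta(P_i)$ and $n$ further functions. If $x,P_1,\dots,P_r$ were independent, Theorem~\ref{gao} would give $\dim X+n\geq g+\rk(t,x)$, which is false. So $x$ lies in the division hull of $\Gamma$.
\end{proof}

\section{Orders of contact in characteristic $p$}\label{contact}

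Choose a localization $R$ of the ring of integers of $K$ at one element, \'etale over $\zz$, over which the objects of Section~\ref{prelims} and the $P_i$ spread out. We keep the same letters, and write $\XX$ for the closure of $X$ in $G$. Cover $\bar S$ by finitely many affine open sets on each of which the following data exist:
\begin{itemize}
\item bases of $H$ and $\Lie G$, and lifts $P_i^\natural$ of the $P_i$ to $G^\natural$;
\item for each $j$, a finite set $\mathcal F_j$ of functions near the zero section of $G$ that vanish on $\XX-x_j$ and lie in the $\mu$-th power of the ideal of the zero section, such that the degree $\mu$ parts $\varphi_\mu$ of the $\varphi\in\mathcal F_j$ cut out $\CC_j$ as a set.
\end{itemize}
By taking powers we may use a single $\mu\geq1$. We extend the lifts additively to $\Gamma$.

Fix a prime of $R$ above $p$. Put $k=\bar\ff_p$ and $W=W(k)$, and fix a corresponding map $R\to W$. For $\xi\in\bar S(k)$, choose one of our open sets containing $\xi$, and write the completed local ring of $\bar S_W$ at $\xi$ as $W[[T]]$. The order of a vector over $k((T))$ is the least order of its entries.

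The logarithm of the formal group of $G$ over $W[[T]]$ is integral in degrees less than $p$. So there are coordinates $z$, with values in $\Lie G$, that agree with the logarithm in these degrees. Then
\begin{equation}\label{multp}
[p](z)\equiv pz+\Phi z^{(p)} \pmod{p\,(z)^p+(z)^{p^2}},
\end{equation}
where $\Phi$ lifts the matrix of $\psi$ and $z^{(p)}$ is the vector of $p$-th powers. Indeed, $[p](z)\equiv pz$ modulo $(z)^p$. Modulo $p$ we have $[p](z)=V(z^{(p)})$, and the Verschiebung $V$ is linear in degrees less than $p$, because the group laws are additive in those degrees.

\begin{definition}
Let $\Pi\subset k((T))^g$ be a plane, and let $e_1,e_2$ be a basis of $\Pi\cap k[[T]]^g$. We call $\Pi$ \emph{$M$-transversal} if, for each $j$, the ideal of $k[[T]][\lambda_1,\lambda_2]$ generated by the forms $\varphi_\mu(\lambda_1e_1+\lambda_2e_2)$ with $\varphi\in\mathcal F_j$ contains $T^M(\lambda_1,\lambda_2)^{2\mu}$.
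\end{definition}

\begin{definition}
An element $y\in\Gamma$ is \emph{minimal at $\xi$} if $y(\xi)=0$, and $y$ is not of the form $py'$ with $y'\in\Gamma$ and $y'(\xi)=0$.
\end{definition}

The point of the next proposition is that its constants do not depend on $p$.

\begin{prop}\label{orders}
There are integers $M,M'\geq1$ such that the following hold for all large $p$ and all $\xi\in\bar S(k)$.
\begin{enumerate}[label=(\alph*)]
\item We have $\ord\det\psi\leq Mp$. In particular, $A$ is generically ordinary modulo $p$.
\item For every plane $\Pi$, the plane spanned by $\psi(\Pi)$ is $M$-transversal.
\item Let $y$ be minimal at $\xi$, and let $a\in k[[T]]^g$ be its coordinate vector modulo $p$. Then $a$ and $\psi(a)$ span an $M$-transversal plane, and $\ord(a\wedge\psi(a))\leq\ord\psi(a)+M$.
\item Let $\gamma\in\Gamma$. Either the pullback along $\gamma$ of the ideal of $\XX$ contains a series of order at most $M'$ modulo $p$, or $\gamma\equiv x_j$ modulo $(p,T^{M+1})$ for some $j$.
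\end{enumerate}
\end{prop}
\begin{proof}
In each case we consider a sequence of counterexamples in which $p$ and the relevant constant tend to infinity. Fix a non-principal ultrafilter, to which the words `almost all' refer. The ultraproduct $k'$ of the fields $k$ has characteristic zero and contains $K$. Passing to the ultraproduct coefficient by coefficient sends a sequence of power series to its \emph{limit} in $k'[[T]]$. This is a ring homomorphism commuting with $d/dT$, and the limit is non-zero exactly when almost all the orders are bounded by one constant. Thus sequences of $k[[T]]$-points of an $R$-scheme of finite type have limits.

The tautological points of $\bar S$ converge to a point that is unramified at $T=0$. It defines a non-constant point $t\in S(F)$, where $F=k'((T))$. Since $\nabla$ and $\vartheta$ have poles of fixed order along the boundary, they commute with limits.

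We use the following remark twice. Suppose that the limits of two sequences of vectors in $k[[T]]^g$ span a plane meeting each $\CC_j$ only in $0$. Then the planes spanned by the vectors are almost all $M$-transversal for a single $M$. Indeed, their saturated bases converge to a basis of the limit plane. Binary forms of degree $\mu$ without a common zero generate all forms of degree $2\mu$, so the limit plane is $M$-transversal for some $M$. By Nakayama's lemma this can be checked modulo $T^{M+1}$.

(a) By Proposition~\ref{cartier}, the images of $ds$ converge to a stable subspace of dimension $g$. By Proposition~\ref{diff}(a) the limit of $\det\psi$ is non-zero. Hence $\det\psi\neq0$ for large $p$. It is a section of $(\det\Lie G)^{\otimes(1-p)}$ on $\bar S_k$, which bounds its order.

(b) If $e_1,e_2$ is a saturated basis of $\Pi$, the limits of $\Psi(e_1)$ and $\Psi(e_2)$ are independent and horizontal. Apply Proposition~\ref{diff}(b) and the remark.

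(c) Write $a$ as a multiple of a vector $a'$ of order zero. The limit $h$ of $\Psi(a')$ is horizontal and non-zero at $T=0$. The limit of $y^\natural$ is the sum of a section of $\omega$ and a point of the formal group, so it has a logarithm $\tilde z$. The image $z$ of $\tilde z$ is the limit of $a$, because $p\to\infty$.

Suppose first that $y\notin p\Gamma$ for almost all terms. Then $\nabla\tilde z=\sum b_i\vartheta(P_i^\natural)$, where $b\neq0$ is the limit of the coefficient vectors of $y$ modulo $p$. Otherwise $y=py'$, with $y'(\xi)$ of order $p$. Then $\vartheta(y^\natural)=0$, so $\tilde z$ is horizontal. By Proposition~\ref{cartier}, the values of $\tilde z$ and $h$ at $T=0$ are independent. In both cases Proposition~\ref{diff}(b) shows that $z$ and $\bar h$ span a plane meeting each $\CC_j$ only in $0$. So $\ord(a\wedge\psi(a'))$ is bounded, and the remark gives the transversality.

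(d) Fix $M$ as in (a)--(c). If the first alternative fails with $M'\to\infty$, the limit $x$ of the sections $\gamma$ lies in $X_t(F)$. The limit $x^\natural$ of the $\gamma^\natural$ satisfies $\vartheta(x^\natural)=\sum b_i\vartheta(P_i^\natural)$ with $b_i\in k'$. Proposition~\ref{diff}(d), with $\VV=0$, gives $x=x_j(t)$. So the second alternative holds for almost all terms.
\end{proof}

\section{Solutions in one residue disc}\label{onedisc}

From now on we fix a prime $p\geq100M$ for which Proposition~\ref{orders} holds. We embed $\bar K$ in an algebraic closure of $W[1/p]$, with valuation $v$ normalized by $v(p)=1$. The \emph{residue disc} of $\xi$ is the set of points of $\bar S$ over this field that reduce to $\xi$.

\begin{prop}\label{disc}
There is an integer $N_p$ such that for every $\gamma\in\Gamma$ with $\gamma(S)\not\subset X$, each residue disc contains at most $N_p$ points $t$ with $\gamma(t)\in X$.
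\end{prop}
\begin{proof}
In the first alternative of Proposition~\ref{orders}(d) there are at most $M'$ such points, by Weierstrass preparation. In the second, $\delta=\gamma-x_j$ is non-zero, and we can write $\delta=p^\ell y$ with $y$ minimal at $\xi$. By Proposition~\ref{orders}(c) the coordinate vector of $y$ has order at most $M$ modulo $p$, so $\ell\geq1$. We have to bound the number of common zeros of the series $\varphi(\delta)\in W[[T]]$, for $\varphi\in\mathcal F_j$. The idea is that near the rim of the disc, the direction of $\delta(t)$ is close to a transversal plane.

\emph{Step 1: the multiples of $y$ modulo $p$.}
Let $z_i\in W[[T]]^g$ be the coordinate vector of $p^iy$. Let $a_0$ be the reduction of $z_0$, and put
\[ a_{i+1}=\psi(a_i),\qquad n_i=\ord a_i,\qquad \alpha_i=\ord(a_i\wedge a_{i+1})-n_i-n_{i+1}. \]
By Proposition~\ref{orders}(b) and (c), the vectors $a_i$ and $a_{i+1}$ span an $M$-transversal plane for every $i$. We have $n_0\geq1$ and $n_0+\alpha_0\leq M$. The elementary divisors of $\psi$ and of $\wedge^2\psi$ have order at most $Mp$. Hence $pn_i\leq n_{i+1}\leq pn_i+Mp$ and $\alpha_{i+1}\leq p\alpha_i+Mp$. Using also \eqref{multp}, we find by induction
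\begin{equation}\label{growth}
p^i\leq n_i\leq3Mp^i,\qquad \alpha_i\leq3Mp^i,\qquad z_i\equiv a_i \pmod{p,\,T^{p^{i+1}}}.
\end{equation}

\emph{Step 2: an estimate near the rim.}
Let $t$ be a point of the disc with $\epsilon=v(T(t))\leq p^{-2}$. We claim that
\begin{equation}\label{rim}
v\bigl(\varphi(\delta(t))\bigr)\leq\mu(\ell+1)+1\quad\text{for some }\varphi\in\mathcal F_j.
\end{equation}
Let $i$ be the largest integer with $0\leq i<\ell$ and $p^i\epsilon\leq2/p$. Put $\theta=p^i\epsilon$ and $\rho=p\theta/4$, so that $25M\theta\leq\rho\leq1/2$. Choose lifts $e_1,e_2\in W[[T]]^g$ of a saturated basis of the plane spanned by $a_i$ and $a_{i+1}$, and $u\in W[[T]]$, such that modulo $p$
\[ a_i=T^{n_i}e_1,\qquad a_{i+1}=T^{n_{i+1}}(ue_1+T^{\alpha_i}e_2). \]
We now evaluate everything at $t$, and write $O(x)$ for a quantity of valuation at least $x$. As $\min(1,p\theta)\geq2\rho$ and $n_i\epsilon\leq\rho$, we get from \eqref{growth}
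\[ z_i=T^{n_i}\bigl(e_1+O(\rho)\bigr). \]
Therefore $\Phi z_i^{(p)}=T^{pn_i}\bigl(\Phi e_1^{(p)}+O(\min(1,p\rho))\bigr)$. Since $(n_{i+1}-pn_i)\epsilon\leq Mp\epsilon\leq\min(M/p,4M\rho)$, this gives
\[ \Phi z_i^{(p)}=T^{n_{i+1}}\bigl(ue_1+T^{\alpha_i}e_2+O(\rho)\bigr). \]
Put $\beta=\min(1+n_i\epsilon,\,n_{i+1}\epsilon)$. The error terms in \eqref{multp} have valuation at least $\beta+\rho$, because $(p-1)n_i\epsilon\geq\rho$ and $p^2\theta\geq3Mp\theta+\rho$. So
\[ z_{i+1}=(pT^{n_i}+uT^{n_{i+1}})\,e_1+T^{n_{i+1}+\alpha_i}\,e_2+O(\beta+\rho). \]
The smaller of the valuations of the two coefficients lies between $\beta$ and $\beta+3M\theta$. For the upper bound, use the second coefficient if $\beta=n_{i+1}\epsilon$ and the first one otherwise. Note that
\[ \rho-3M\theta\geq2M\epsilon,\qquad \beta\geq\min(1,p\theta)\geq2M\epsilon,\qquad \beta+3M\theta\leq2. \]
If $i+1<\ell$, then $\beta\geq2/p$ by the choice of $i$. By \eqref{multp}, each further multiplication by $p$ then multiplies the coordinate vector by $p$, with a relative error of valuation at least $(p-1)\beta-1\geq1/2$. In all cases we conclude that
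\[ z_\ell=\lambda\bigl(\lambda_1e_1+\lambda_2e_2+O(2M\epsilon)\bigr), \]
where $\min(v(\lambda_1),v(\lambda_2))=0$ and $2M\epsilon\leq v(\lambda)\leq\ell+1$. Hence
\[ \varphi(\delta(t))=\lambda^\mu\bigl(\varphi_\mu(\lambda_1e_1+\lambda_2e_2)+O(2M\epsilon)\bigr). \]
As $M\epsilon<1$, transversality gives a $\varphi\in\mathcal F_j$ with $v(\varphi_\mu(\lambda_1e_1+\lambda_2e_2))\leq M\epsilon$. This proves \eqref{rim}.

\emph{Step 3: counting zeros.}
By \eqref{rim}, all common zeros satisfy $v(T)>p^{-2}$. Choose $t_1$ with $v(T(t_1))=p^{-2}$, and let $f=\varphi(\delta)$ satisfy \eqref{rim} at $t_1$. On the closed disc $v(T)\geq p^{-2}/2$ we have $v(z_0)\geq p^{-2}/2$ and $v(z_{i+1})\geq\min(v(z_i)+1,\,pv(z_i))$. So $v(z_\ell)\geq\ell-2$ and $v(f)\geq\mu(\ell-2)$ on this disc. If $f$ has $e$ zeros with $v(T)>p^{-2}$, then dividing by the corresponding linear factors and applying the maximum principle gives
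\[ v(f(t_1))\geq\mu(\ell-2)+\frac{e}{2p^2}. \]
Thus $e\leq2p^2(3\mu+1)$, independently of $\ell$.
\end{proof}

\section{The residue discs containing solutions}\label{manydiscs}

The purpose of this section is to prove the following.

\begin{prop}\label{discs}
The set $E(X,\Gamma)$ meets only finitely many residue discs.
\end{prop}

\subsection{Serre--Tate coordinates}
Let $\Lambda$ be the completed strict henselization of $S_W$ at the generic point of its special fiber, and let $T$ now be an \'etale coordinate there. By Proposition~\ref{orders}(a), the abelian scheme $A_\Lambda$ has ordinary reduction. Identify its formal group with $\hat{\mathbb G}_m^g$, with coordinates $u_1,\dots,u_g$, and put $A_n=A_\Lambda/\mu_{p^n}^g$. Multiplication by $p$ induces finite \'etale maps $A_{n+1}\to A_n$.

Let $\Lambda\to D$ be a local homomorphism to a complete noetherian local domain of characteristic zero with separably closed residue field. Put
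\[ \tilde A(D)=\varprojlim A_n(D),\qquad \hat D^\times=\varprojlim D^\times/(D^\times)^{p^n}. \]
Then $\tilde A(D)\to A(D)$ is surjective, and its kernel $Y\cong\zz_p^g$ does not depend on $D$. The $\mu_{p^n}^g$-torsors $A_\Lambda\to A_n$ define a homomorphism
\[ q=(q_1,\dots,q_g)\colon\tilde A(D)\to(\hat D^\times)^g. \]
A point of the formal group has a canonical lift to $\tilde A(D)$, and on this lift $q_a=u_a$. Let $\hat\Omega_D$ be the module of continuous absolute differentials of $D$. It is finitely generated if the residue field has a finite $p$-basis, which we assume whenever we use it.

\begin{prop}\label{serretate}
There are a functorial homomorphism $s\colon\tilde A(D)\to A^\natural(D)$ over $A(D)$, injective on $Y$, and horizontal vectors $h_1,\dots,h_g\in H_\Lambda$ with $\bar h_a=u_a\,\partial/\partial u_a$, such that
\[ \vartheta(s(\tilde x))=\sum_ah_a\dlog q_a(\tilde x)\quad\text{in } H\otimes\hat\Omega_D. \]
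If $\tilde x$ lies above $x$, the forms $\dlog q_a(\tilde x)$ lie in the module spanned by $dT$ and the differentials of the coordinates of $x$.
\end{prop}
\begin{proof}
Work modulo $p^n$. As $p^n$ kills $\omega$, the rule $y\mapsto p^ny^\natural$ defines a homomorphism $A\to A^\natural$. It sends $\mu_{p^n}^g$ into a vector group, hence kills it, and so induces $s_n\colon A_n\to A^\natural$. The $s_n$ are compatible and define $s$. If $y\in Y\setminus pY$, then $s(y)\in\omega$ is non-zero modulo $p$ by Proposition~\ref{cartier}. So $s$ is injective on $Y$.

The torsor $A\to A_n$ is locally given by $g$ units, unique up to $p^n$-th powers. Their logarithmic differentials glue to closed additive $1$-forms $\eta_1,\dots,\eta_g$ on $A_n$. On the formal group they are the $\dlog u_a$, so modulo $dT$ they form a basis of the invariant differentials. Hence there are unique $h_a\in H_\Lambda/p^n$ such that $s_n^*\vartheta-\sum h_a\eta_a$ is a multiple of $dT$. The coefficient of $dT$ is an additive function on an abelian scheme, so it vanishes. Since $\vartheta$ is closed we get $\sum\nabla h_a\wedge\eta_a=0$, so the $h_a$ are horizontal. Projecting to $\Lie A$ gives the value of $\bar h_a$. The last assertion holds modulo $p^n$ because $A_n\to A$ is \'etale. Now let $n$ tend to infinity.
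\end{proof}

\subsection{Points with generic reduction}
Let $k'\supset k$ be algebraically closed, and let $\mathcal O$ be a discrete valuation ring that is a finite extension of $W(k')$. Let $t\in S(\mathcal O)$ reduce to the generic point of $S_k$, and extend $t$ to a map $\Lambda\to\mathcal O$. For $x\in A_t(\mathcal O)$ and $b\in\zz_p^r$ we write $x\sim b$ if
\[ x-\sum b_i'P_i(t)\in p^nA_t(\mathcal O) \]
for all $n$ and all $b'\in\zz^r$ congruent to $b$ modulo $p^n$.

\begin{prop}\label{generic}\leavevmode
\begin{enumerate}[label=(\alph*)]
\item If $x\in X_t(\mathcal O)$ and $x\sim b$, then $x=x_j(t)$ for some $j$.
\item If $w\in p\Lie A_t$ lies in some $\CC_j$ and $\exp w\sim b$, then $w=0$ and $b=0$.
\item The $p$-primary torsion subgroup of $A_t(\mathcal O)$ is finite.
\end{enumerate}
\end{prop}
\begin{proof}
Fix lifts $\tilde P_i\in\tilde A(\Lambda)$. Suppose that $x\sim b$, and let $\tilde x\in\tilde A(\mathcal O)$ be a lift of $x$. Since $Y$ is compact, there is a $y\in Y$ such that
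\begin{equation}\label{qrel}
q'=q(\tilde x)\,q(y)^{-1}\prod q(\tilde P_i)^{-b_i}\quad\text{is trivial in }(\hat{\mathcal O}^\times)^g.
\end{equation}
We apply the appendix. Let $k_0$ be the separable closure in $k'$ of the field generated over $k$ by the residues of the coordinates of $t$ and $x$, and in case (b) also of $w/p$. By Proposition~\ref{small}(a) there is a small ring $D\subset\mathcal O$ containing these coordinates and the image of $\Lambda$. Then $\tilde x$ and $q'$ are defined over $D$. By Proposition~\ref{rigid}, after enlarging $D$ the linear relations between the forms $\dlog q_a'$ over $F=\Frac D$ are spanned by relations with constant coefficients. If these forms span a space of dimension $n$, it follows that
\[ \sum h_a\dlog q'_a\in\VV\otimes\Omega,\qquad \Omega=\hat\Omega_D\otimes F, \]
where $\VV$ is spanned by $n$ independent constant combinations of the $h_a$. In particular $\VV$ is stable. By Proposition~\ref{small}(b) we are in the setting of Proposition~\ref{diff}, and $t$ is non-constant. Put $\kappa=\sum b_i\vartheta(s(\tilde P_i))$.

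(a) By Proposition~\ref{serretate} we have $\vartheta(s(\tilde x-y))-\kappa\in\VV\otimes\Omega$ and $n\leq\rk(t,x)$. Apply Proposition~\ref{diff}(d).

(b) Write $w=\sum w_a\bar h_a$, and let $\tilde x$ be the canonical lift of $\exp w$. Then $q_a(\tilde x)=\exp w_a$, so $n\leq\rk(t,w)$. The vector $\tilde w=\sum w_ah_a-s(y)$ has image $w$ and satisfies $\nabla\tilde w-\kappa\in\VV\otimes\Omega$. By Proposition~\ref{diff}(c) we get $b=0$ and $\tilde w=0$. Hence $w=0$, and also $y=0$.

(c) Otherwise there is a non-zero sequence $(y_n)$ in $A_t(\mathcal O)$ with $y_0=0$ and $py_{n+1}=y_n$. Its image in $\tilde A(\mathcal O)$ is an element $y\in Y$ with $q(y)=1$. This is \eqref{qrel} with $\tilde x=0$ and $b=0$, so the argument for (b), with the cone $\{0\}$, gives $y=0$. Then $y_n\in\mu_{p^n}^g(\mathcal O)$ for all $n$. But $\mathcal O$ contains only finitely many roots of unity of $p$-power order.
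\end{proof}

\begin{proof}[Proof of Proposition~\ref{discs}]
Suppose that $\gamma_n(t_n)\in X$ and $\gamma_n(S)\not\subset X$, where the $t_n$ have distinct reductions in $S(k)$. The conjugates of $t_n$ over $W[1/p]$ lie in the same residue disc and are solutions for the same $\gamma_n$. By Proposition~\ref{disc}, the field generated by $t_n$ has degree at most $N_p$ over $W[1/p]$. Let $\mathcal O_n$ be its ring of integers.

Fix a non-principal ultrafilter, and let $\mathcal O$ be the inverse limit over $e$ of the ultraproducts of the rings $\mathcal O_n/p^e$. As the ramification is bounded, $\mathcal O$ is a discrete valuation ring, finite over $W(k')$, where $k'$ is the ultrapower of $k$. The $t_n$ have a limit $t\in S(\mathcal O)$ with generic reduction. Let $x\in X_t(\mathcal O)$ be the limit of the $\gamma_n(t_n)$, and let $b\in\zz_p^r$ be the limit of the coefficient vectors of the $\gamma_n$. Then $x\sim b$, so $x=x_j(t)$ by Proposition~\ref{generic}(a).

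Thus $\delta_n=\gamma_n-x_j$ is non-zero, and $\delta_n(t_n)=\exp w_n$ with $v(w_n)\to\infty$ along the ultrafilter. Let $e_n$ be the largest integer with $\delta_n\in p^{e_n}\Gamma$ and $v(w_n)\geq e_n+1$. Put $\delta_n'=p^{-e_n}\delta_n$ and $w_n'=p^{-e_n}w_n$, and let $b'\in\zz_p^r$ and $w'\in p\Lie A_t$ be their limits. By the choice of $e_n$ we have $(b',w')\neq(0,0)$. For $\varphi\in\mathcal F_j$, the equation $\varphi(\exp w_n)=0$ gives $v(\varphi_\mu(w_n'))\geq v(w_n)$. Hence $w'\in\CC_j$.

The point $\delta_n'(t_n)-\exp w_n'$ is killed by $p^{e_n}$. Non-zero torsion points cannot converge to zero, since they lie outside $\exp(p\Lie A)$. So by Proposition~\ref{generic}(c), almost all these points are killed by a fixed power $p^e$. It follows that $\exp(p^ew')\sim p^eb'$, contradicting Proposition~\ref{generic}(b).
\end{proof}

\section{Proof of Theorems \ref{degree}, \ref{finite} and \ref{tuples}}\label{proofs}

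\begin{proof}[Proof of Theorem~\ref{degree}]
Let $\gamma(t)\in X$ with $\gamma(S)\not\subset X$. All $K$-conjugates of $t$ are solutions for the same $\gamma$. They lie in the finitely many discs of Proposition~\ref{discs}, and each disc contains at most $N_p$ of them by Proposition~\ref{disc}.
\end{proof}

As a first consequence we recover, for big monodromy, the theorem of \cite{bc} quoted in the introduction.

\begin{cor}\label{injective}
The specialization map $\Gamma\to A_t(\bar K)$ is injective for all but finitely many $t\in S(\bar K)$.
\end{cor}
\begin{proof}
Take for $X$ the zero section. The exceptional points have bounded degree by Theorem~\ref{degree}, and bounded height by \cite[Theorem C]{silv}.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{tuples} and~\ref{finite}]
We keep the reductions of subsection~\ref{reductions}, and suppose that a sequence as in Theorem~\ref{tuples} exists. By Theorem~\ref{degree}, all the $t_{n,l}$ are defined over one finite extension $L$ of $\qq_p$. Since $\bar S(L)$ is compact, we may assume that for each $l$ the sequence $t_{n,l}$ converges.

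Take small closed discs $\Delta_l$ around the limits. The integral points of a fiber of $G^\natural$ over $L$ form a compact group. So if the discs are small enough, there is an $N\geq1$ such that $NP_i^\natural=\exp\tilde z_{l,i}$ on $\Delta_l$, where the $\tilde z_{l,i}$ are rigid analytic sections of $H$ of valuation at least one. Write $z_{l,i}$ for their images in $\Lie G$. Passing to a subsequence, we may assume that $t_{n,l}\in\Delta_l$ and $\gamma_n=\gamma_0+N\sum b_{n,i}P_i$, with $\gamma_0\in\Gamma$ fixed and $b_{n,i}\in\zz$.

In the product of $\prod\Delta_l$ with the closed unit polydisc of dimension $r$, consider the analytic subset defined by
\[ y_l:=\gamma_0(t_l)+\exp\Bigl(\sum_ib_iz_{l,i}(t_l)\Bigr)\in\XX\qquad(l=1,\dots,d). \]
One of its finitely many irreducible components contains infinitely many of the points $(t_{n,l},b_{n,i})$. Let $F$ be the function field of this component. Noether normalization gives commuting derivations of $F$ whose constants are algebraic over $L$. So each $t_l\in S(F)$ is non-constant, by (c). The $A_{t_l}$ are pairwise non-isogenous over $\bar F$, by (b), as isogenies specialize. If $y_l=x_j(t_l)$ for some $l$ and $j$, then the non-zero section $\gamma_n-x_j$ vanishes at $t_{n,l}$ for infinitely many $n$, contradicting Corollary~\ref{injective}. Hence $y_l,P_1(t_l),\dots,P_r(t_l)$ are linearly independent for each $l$.

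We have the differential equations
\[ \nabla\tilde z_{l,i}=N\vartheta(P_i^\natural),\qquad \vartheta(y_l^\natural)=\vartheta(\gamma_0^\natural)+\nabla\Bigl(\sum_ib_i\tilde z_{l,i}\Bigr) \]
for the evident lifts $y_l^\natural$. Embed these data in a field of meromorphic functions by Seidenberg's theorem. Integration shows that $\zeta(y_l)$ lies in the field generated over $\cc$ by $\tau(t_l)$, the $\zeta(P_i(t_l))$ and the $r$ functions $b_i$. The latter are the same for all $l$. Theorem~\ref{gao} therefore gives
\[ d(g+1-c)+r\geq dg+1, \]
that is, $r>d(c-1)$. This contradiction proves the first assertion of Theorem~\ref{tuples}. The second follows by taking for the $t_{n,l}$ conjugates of points in distinct Galois orbits. Theorem~\ref{finite} is the case $d=1$.
\end{proof}

\section{Proof of Corollary \ref{fractions}}\label{cf}

Let $S$ be the affine line with the critical values of $f$ removed. Let $J\to S$ be the jacobian of the family of genus $g$ curves $y^2=f(x)-t$, and let $P=[\infty_--\infty_+]\in J(S)$.

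Join a base point of $S(\cc)$ to the critical values by disjoint paths. The corresponding loops act on the roots of $f-t$ as half-twists along the edges of a planar spanning tree, and these generate the braid group \cite{serg}. By \cite{acampo}, the family $J$ has big monodromy. The standard generators of the braid group act as transvections along cycles that generate the first integral homology. So there are no non-zero invariants modulo any integer, and $J(S)$ is torsion-free. As $P\neq0$, it has infinite order.

Let $X\subset J$ consist of the classes $[\mathfrak d-(g-2)\infty_+]$ with $\mathfrak d$ effective of degree $g-2$. It has codimension two. By the Mordell--Lang theorem there is an $n_0$ such that $NP$ is not contained in $X$ for $N\geq n_0$. By Theorem~\ref{finite}, for all but finitely many algebraic $t$ we have $NP(t)\notin X$ for all $N\geq n_0$. The same holds trivially for transcendental $t$.

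Let $p_n/q_n=[a_0,\dots,a_{n-1}]$ be a convergent, and put $N=\deg p_n=\deg q_n+g+1\geq n$. The function $p_n-q_ny$ has a pole of order $N$ at $\infty_-$, no other pole, and a zero of order $\deg q_n+\deg a_n$ at $\infty_+$; see \cite{zannier}. If $\deg a_n\geq3$, its divisor has the form
\[ \mathfrak d+(N-g+2)\infty_+-N\infty_- \]
with $\mathfrak d$ effective of degree $g-2$. Then $NP(t)\in X$, and so $n<n_0$. \qed

\appendix

\section{Frobenius and logarithmic differentials}

Let $k'$ be an algebraically closed field of characteristic $p$. Let $\mathbb K$ be an algebraic closure of $\Frac W(k')$, with ring of integers $\bar{\mathcal O}$, and extend the Frobenius of $W(k')$ to an automorphism $\sigma$ of $\mathbb K$. Let $k_0\subset k'$ be a separable closure of a finitely generated field, and fix a Cohen ring $C\subset W(k')$ with residue field $k_0$.

We recall that a Cohen ring is formally \'etale over the polynomial ring over $\zz$ on lifts $y_i$ of a $p$-basis of its residue field. So a local homomorphism from it to a complete noetherian local ring is determined by the map on residue fields and the images of the $y_i$, and any compatible choice of these occurs.

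\begin{definition}
A subring of $\bar{\mathcal O}$ is \emph{small} if it is the image of $C[[Z_1,\dots,Z_n]]$ under evaluation of the $Z_i$ at elements of the maximal ideal of $\bar{\mathcal O}$.
\end{definition}

Small rings are complete noetherian local domains with residue field $k_0$. They form a directed family, and every element of $\bar{\mathcal O}$ with residue in $k_0$ lies in one of them.

\begin{prop}\label{small}\leavevmode
\begin{enumerate}[label=(\alph*)]
\item Let $\mathcal O\subset\bar{\mathcal O}$ be a discrete valuation ring finite over $W(k')$. Let $C'\to\mathcal O$ be a local homomorphism from a Cohen ring whose residue field has a finite $p$-basis and is mapped into $k_0$. Then the image lies in a small subring of $\mathcal O$.
\item Let $D$ be small, with fraction field $F$. Then the dual of $\hat\Omega_D\otimes F$ has a basis of commuting derivations of $F$. An element of $D$ killed by all of them has residue in $\bar\ff_p$.
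\end{enumerate}
\end{prop}
\begin{proof}
(a) Choose a small ring $D\subset\mathcal O$ containing the images of lifts of a $p$-basis. There is a map $C'\to D$ with these images and with the given map on residue fields. By uniqueness it is the given map.

(b) By Cohen's structure theorem, $D$ is finite over a power series subring $C[[Z_1,\dots,Z_n]]$. Take the derivations $\partial/\partial Z_i$ and $\partial/\partial y_i$, where the $y_i\in C$ lift a $p$-basis. If an element of $D$ is killed by all of them, so are the coefficients of its minimal polynomial over $C[[Z_1,\dots,Z_n]]$. These coefficients therefore lie in $C$, and it suffices to treat $a\in C$.

By Taylor's formula, the homomorphism $C\to C[[Y_i]]$ with $y_i\mapsto y_i+Y_i$ fixes $a$. Write the residue of $a$ as $\sum a_\nu^{p^e}y^\nu$, with all exponents $\nu_i<p^e$. Modulo $p$ and the $Y_i^{p^e}$, the image of $a$ is $\sum a_\nu^{p^e}(y+Y)^\nu$. So $a_\nu=0$ for $\nu\neq0$. Thus the residue of $a$ lies in $\bigcap_ek_0^{p^e}=\bar\ff_p$.
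\end{proof}

\begin{prop}\label{rigid}
Let $\mathcal O$ be as above, let $D\subset\mathcal O$ be small, and let $q_1,\dots,q_g\in\hat D^\times$ become trivial in $\hat{\mathcal O}^\times$. Then there is a small ring $D'\supset D$ such that the linear relations between the forms $\dlog q_a$ in $\hat\Omega_{D'}\otimes\Frac D'$ are spanned by relations with constant coefficients.
\end{prop}
\begin{proof}
By Proposition~\ref{small}(a), applied to $\sigma|_C$, the image under $\sigma$ of a small ring is contained in a small ring. So $\sigma$ acts semilinearly on the direct limit $\Omega_\infty$ of the spaces $\hat\Omega_{D'}\otimes_{D'}\mathbb K$, taken over all small rings $D'$.

Let $D'$ be a small ring containing $D$ and $\sigma(D)$, with maximal ideal $\mathfrak m$, and let $q$ be one of the $q_a$. We claim that $\sigma(q)=q^p$ in $\hat D'^\times$. Represent $q$ by units $q^{(n)}\in D^\times$ such that $q^{(n+1)}/q^{(n)}$ is a $p^n$-th power, and put $u_n=\sigma(q^{(n)})/(q^{(n)})^p$. As $\sigma$ induces the $p$-th power map on residue fields, $u_n$ lies in $1+\mathfrak m$, and $u_{n+1}/u_n$ is a $p^n$-th power in $1+\mathfrak m$. So the $u_n$ converge to some $u\in1+\mathfrak m$, and $u/u_n$ is a $p^n$-th power in $D'$. On the other hand $q^{(n)}$ is a $p^n$-th power in $\mathcal O$. So $u_n$ is the $p^n$-th power of a principal unit in a fixed finite extension of $W(k')$, and hence tends to $1$ there. Thus $u=1$, which proves the claim.

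It follows that $\sigma(\dlog q_a)=p\dlog q_a$ in $\Omega_\infty$. The space $\mathcal R\subset\mathbb K^g$ of linear relations between these forms is therefore stable under $\sigma$, and so its reduced echelon basis is fixed by $\sigma$. An element of $\mathbb K$ fixed by $\sigma$ is algebraic over $\qq_p$, because its minimal polynomial over $\Frac W(k')$ is fixed by Frobenius. For $D'$ large enough, $\mathcal R$ is already the space of relations in $\hat\Omega_{D'}\otimes\mathbb K$. Its echelon basis then has entries in $\Frac D'$. These entries are algebraic over $\qq_p$, so they are constants.
\end{proof}

\end{document}
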